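\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}

\newcommand{\s}{\mathfrak S}
\newcommand{\B}{\mathfrak B}
\newcommand{\C}{\mathcal C}
\newcommand{\gate}{\mathfrak g}
\newcommand{\nest}{\sqsubseteq}
\newcommand{\pnest}{\sqsubset}
\newcommand{\trans}{\pitchfork}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hull}{hull}

\title{Linear conjugator length in hierarchically acylindrical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every hierarchically acylindrical hierarchically hyperbolic group, any two conjugate elements have a conjugator of linear length. The same holds for simultaneous conjugacy of finite tuples, and under a weaker hypothesis which also covers mapping class groups. This gives a general answer to a question of Abbott and Behrstock, with no restriction on the elements and no passage to powers. We also disprove their conjecture that Morse elements of every finitely generated group have conjugators of linear length: in a finitely presented group with solvable word problem there need not be any recursive bound.
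\end{abstract}

\maketitle

Two conjugate elements $a,b$ of a finitely generated group can be short even though every element conjugating one to the other is long. A set of elements has the \emph{linear conjugator property} if any conjugate pair $a,b$ in the set has a conjugator of length at most a constant times $|a|+|b|$. This is a strong quantitative form of Dehn's Conjugacy Problem; see \cite{BRS} for a survey.

Hyperbolic groups have the linear conjugator property \cite{Lys}, also for finite lists \cite{BH}, and so do right-angled Artin groups \cite{Ser}. In mapping class groups it was proved for pseudo-Anosov elements by Masur--Minsky \cite{MM} and for all elements by Tao \cite{Tao}; see also \cite{BD}. All of these are hierarchically hyperbolic groups in the sense of Behrstock--Hagen--Sisto \cite{BHS1,BHS2}. For that class as a whole, semihyperbolicity \cite{HHP} gives an exponential bound.

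Abbott and Behrstock \cite{AB} proved that the Morse elements of a hierarchically hyperbolic group have the linear conjugator property. Under three algebraic hypotheses on product regions, which fail for mapping class groups, they also found short conjugators between suitable \emph{powers} of conjugate elements of infinite order. They asked for conditions under which the property holds for all elements, and identified elements of finite order as the main obstacle to removing the powers.

Our main theorem shows that one standard geometric condition suffices. A hierarchically hyperbolic group is \emph{hierarchically acylindrical} if, for each domain $U$, the stabilizer of $U$ acts acylindrically on the hyperbolic space $\C U$ after one divides out the elements acting trivially on the part of the structure below $U$; see \cite{DHS,AB}. We need only a coarse version of this, given in Definition~\ref{def:cha}.

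\begin{thmi}\label{A}
Let $(G,\s)$ be a hierarchically hyperbolic group which is hierarchically acylindrical or, more generally, coarsely hierarchically acylindrical. For each $m\geq1$ there is a constant $K$ with the following property. If $(a_1,\dots,a_m)$ and $(b_1,\dots,b_m)$ are simultaneously conjugate in $G$, then there exists $g\in G$ with $ga_i=b_ig$ for all $i$ and
\[
|g|\leq K\sum_{i=1}^m\bigl(|a_i|+|b_i|\bigr).
\]
In particular, $G$ has the linear conjugator property for all elements.
\end{thmi}

The hypothesis holds for mapping class groups and compact special groups, and it is preserved by direct products and relative hyperbolicity (Proposition~\ref{prop:examples}). Thus Tao's theorem is a special case, with a proof that does not use the Nielsen--Thurston classification. The basic groups which fail the hypothesis are the irreducible lattices in products of trees, which are the examples suspected in \cite{AB} of failing the conclusion.

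The following consequence was proved for single elements of mapping class groups by Rafi--Selinger--Yampolsky \cite{RSY}.

\begin{cori}\label{Bcor}
For $G$ and $m$ as in Theorem~\ref{A}, there is a constant $K'$ such that the centralizer of any $a_1,\dots,a_m\in G$ is generated by its elements of length at most $K'(1+\sum|a_i|)$.
\end{cori}

To prove Theorem~\ref{A}, we attach to each $w\in G$ the tuple $(w^{-1}a_iw)_i$. The classical exponential bound counts the values of this tuple along a path and cuts out repetitions \cite{GS}. We construct a path, with steps of linear size, along which only \emph{boundedly many} values occur. The elements $a_i$ are never factored inside the group, so torsion and permutations of domains need no separate treatment.

Abbott and Behrstock also conjectured that the Morse elements of \emph{every} finitely generated group have the linear conjugator property. This is false.

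\begin{thmi}\label{Cthm}
There is a finitely presented group with solvable word problem, containing a Morse element $u$ and a computable sequence of Morse elements $v_1,v_2,\dots$, such that no algorithm decides whether $v_i$ is conjugate to $u$. In particular, no recursive function bounds the conjugator length of Morse elements in this group.
\end{thmi}

\section{Background}

\subsection{Hyperbolic geometry}
We work in a geodesic $\delta$--hyperbolic space and freely use the Morse Lemma and tree approximation \cite{CDP}. The \emph{hull} of a set is the union of the geodesics joining its points. Hulls are uniformly quasiconvex, so the next lemma is the usual description of the shortest segment between two quasiconvex sets. Nearest points are understood up to an error of $1$.

\begin{lem}\label{lem:bridge}
For each $\kappa$ there is $\theta=\theta(\kappa,\delta)$ as follows. Let $X,Y$ be nonempty sets whose hulls are at distance $\sigma$, and let $y\in Y$. Let $p$ be $\kappa$--close to a point of $\hull(X)$ nearest to $y$, and let $q$ be $\kappa$--close to a point of $\hull(Y)$ nearest to $p$. Then $|d(p,q)-\sigma|\leq\theta$. If $\sigma\geq\theta$, then $[p,q]$ lies in the $\theta$--neighborhood of every geodesic from $\hull(X)$ to $\hull(Y)$.
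\end{lem}

We write $\tau(b)$ for the stable translation length of an isometry $b$. Every point is moved by at least $\tau(b)$.

\begin{lem}\label{lem:isom}
There is $C=C(\theta,\delta)\geq\theta$ as follows. Let $b$ be an isometry, and let $\beta$ be a unit speed geodesic lying in the $\theta$--neighborhood of every geodesic from $[x,bx]$ to $[y,by]$, for some points $x,y$. Then:
\begin{enumerate}
\item $b$ moves each point of $\beta$ by at most $\tau(b)+C$;
\item for some $t(b)\in\{\pm\tau(b)\}$ we have $d\bigl(b\beta(s),\beta(s+t(b))\bigr)\leq C$ whenever both points are defined;
\item if $\tau(b)\geq C$, then $\beta$ lies in the $C$--neighborhood of a $b$--invariant $(C,C)$--quasigeodesic line.
\end{enumerate}
\end{lem}

\begin{proof}
For any $z$, the midpoint of $[z,bz]$ is moved by at most $\tau(b)+O(\delta)$. The displacement of a point on a geodesic exceeds the larger of the displacements of its endpoints by at most $O(\delta)$. See \cite[Chapters 9--10]{CDP}. Applying these facts to a geodesic joining the midpoints of $[x,bx]$ and $[y,by]$ gives (1). This implies (2) when $\tau(b)$ is bounded. When $\tau(b)$ is large, (1) shows that for $w\in\beta$ the union of the segments $b^i[w,bw]$ is a uniform quasigeodesic. These lines have the same endpoints, so they are uniformly close to each other. This gives (2) and (3).
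\end{proof}

\subsection{Hierarchically hyperbolic groups}
We use the definition in \cite{AB}. Thus $G$ has a left-invariant word metric $d$ and acts cofinitely on a set $\s$ of \emph{domains}. Any two domains are nested ($\nest$), orthogonal ($\perp$), or transverse ($\trans$), and there is a unique $\nest$--maximal domain $S$. We write $V\pnest U$ for \emph{proper} nesting. Each domain $U$ has a $\delta$--hyperbolic space $\C U$ and a uniformly coarsely Lipschitz projection $\pi_U\colon G\to\C U$. If $V\pnest U$ or $V\trans U$, there is a uniformly bounded set $\rho^V_U\subseteq\C U$. These data are $G$--equivariant.

We write $d_U(x,y)$ for the diameter of $\pi_U(x)\cup\pi_U(y)$, and use the same convention for the sets $\rho^V_U$. If $b$ fixes $U$, then $\tau_U(b)$ is its stable translation length on $\C U$. There are constants $E\geq 1$ and $r$ for which the following hold \cite{BHS2}.

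\begin{itemize}
\item \emph{Complexity.} Chains in $\s$ have bounded length, and a pairwise orthogonal set has at most $r$ elements. In particular, $V$ and $gV$ are always equal, orthogonal, or transverse. If $V\nest U$ and $U\perp W$, then $V\perp W$.
\item \emph{Consistency.} If $V\trans U$, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\leq E$ for all $x$.
\item \emph{Partial realization.} For each $V$ there is $o\in G$ with $d_W(o,\rho^V_W)\leq E$ for all $W\trans V$.
\item \emph{Bounded geodesic image.} If $V\pnest U$ and $d_V(x,y)\geq E$, then $\rho^V_U$ lies in the $E$--neighborhood of every geodesic from $\pi_U(x)$ to $\pi_U(y)$.
\item \emph{Large links.} The domains $V\pnest U$ with $d_V(x,y)\geq E$ are each nested in one of at most $E\,d_U(x,y)+E$ domains $T\pnest U$.
\item \emph{Passing up} \cite[Lemma 2.5]{BHS2}. For each $R$ there is $P$ such that, if $P$ distinct domains $V_i\pnest T$ have $d_{V_i}(x,y)\geq E$, then there are $i$ and $W$ with $V_i\pnest W\nest T$ and $d_W(x,y)\geq R$.
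\item \emph{Distance formula.} For each $R\geq E$, the sum of those $d_V(x,y)$ which are at least $R$ equals $d(x,y)$, up to multiplicative and additive constants depending on $R$.
\end{itemize}

The words \emph{bounded} and \emph{uniform}, and the notation $O(\cdot)$, refer to constants depending only on $(G,\s)$ and on constants fixed earlier. We write $\xi\approx\eta$ for points at bounded distance, and $x\approx_Vy$ for $\pi_V(x)\approx\pi_V(y)$.

\begin{lem}\label{lem:compare}
Suppose $d_V(x,y)\leq\sum_{i=1}^kd_V(x_i,y_i)+D$ for every $V\in\s$. Then $d(x,y)=O\bigl(1+\sum_id(x_i,y_i)\bigr)$, with a constant depending on $k\geq0$ and $D$.
\end{lem}

\begin{proof}
If $d_V(x,y)\geq2(kE+D)+E$, then $d_V(x,y)$ is at most twice the sum of those $d_V(x_i,y_i)$ which are at least $E$. Apply the distance formula to both sides.
\end{proof}

\subsection{Gate maps and product regions}
For a finite nonempty $X\subseteq G$ and $z\in G$, there is a \emph{gate} $\gate_X(z)\in G$. Its projection to each $\C V$ is close to a point of $\hull(\pi_V(X))$ nearest to $\pi_V(z)$, with a constant independent of $X$ \cite[Lemma 5.5 and Section 6]{BHS2}. We fix $\theta$ and $C$ by applying Lemmas~\ref{lem:bridge} and~\ref{lem:isom} to this constant. A \emph{bridge} between finite sets $X,Y\subseteq G$ is a pair
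\[
p=\gate_X(y),\qquad q=\gate_Y(p),\qquad\text{where }y\in Y.
\]
Lemma~\ref{lem:bridge} describes the projection of a bridge to every $\C V$.

Let $\B$ be a set of pairwise orthogonal domains. We write $V\perp\B$ if $V$ is orthogonal to every member of $\B$. Given $z\in G$ and points $z_U\in G$ for $U\in\B$, there is a point $w\in G$ such that
\begin{equation}\label{eq:product}
\pi_V(w)\approx
\begin{cases}
\pi_V(z_U)&\text{if }V\nest U\in\B,\\
\pi_V(z)&\text{if }V\perp\B,\\
\rho^U_V&\text{if }U\in\B\text{ and either }U\trans V\text{ or }U\pnest V.
\end{cases}
\end{equation}
These cases cover all domains. For one domain this is the standard product region \cite[Construction 5.10]{BHS2}. The general case follows by iteration, because $\rho^U_V\approx\rho^{U'}_V$ when $U\perp U'$ and both are defined \cite[Lemma 1.5]{DHS}. We write $w=[z\,;(z_U)_{U\in\B}]$, or $[z\,;z_U]_U$ if $\B=\{U\}$.

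Consistency and bounded geodesic image give the following estimate. If $d_U(x,y)>2E$, and either $U\trans V$ or $U\pnest V$, then
\begin{equation}\label{eq:near}
d_V(x,\rho^U_V)\leq d_V(x,y)+2E.
\end{equation}

\subsection{Detecting axial elements}
Set $N=r!$, $R_0=\theta+10E$ and $R_1=R_0+2E$.

\begin{defn}
An element $f\in G$ \emph{pushes} a domain $V$ if $fV\trans V$ and $d_V(\rho^{f^{-1}V}_V,\rho^{fV}_V)\geq R_0$.
\end{defn}

\begin{lem}\label{lem:push}
Suppose $fV\trans V$, and $d_V(x',y')\geq R_1$ for all $x'\in\{x,f^{-1}x\}$ and $y'\in\{y,f^{-1}y\}$. Then $f$ pushes $V$.
\end{lem}

\begin{proof}
Both $d_V(x,y)$ and $d_{fV}(x,y)$ exceed $2E$. So at most one of $x,y$ is $E$--close to $\rho^{fV}_V$, and at most one is $E$--close to $\rho^V_{fV}$. By consistency, after possibly exchanging $x$ and $y$, we have $d_V(y,\rho^{fV}_V)\leq E$ and $d_{fV}(x,\rho^V_{fV})\leq E$. The second inequality says that $d_V(f^{-1}x,\rho^{f^{-1}V}_V)\leq E$. Now use $d_V(f^{-1}x,y)\geq R_1$.
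\end{proof}

Positive translation lengths on the spaces $\C U$ are not bounded below in general \cite{AHPZ}. The next lemma supplies the bound we need. It is related to the uniform undistortion theorem of \cite{AHPZ}, and its proof begins with the usual ping-pong induction for the consistency inequality, as in \cite{BBF}.

\begin{lem}\label{lem:axial}
There is a uniform $\tau_0\in(0,1]$ such that if $g$ pushes $V$, then there is a domain $U$ with $V\pnest U$, $g^NU=U$ and $\tau_U(g^N)\geq\tau_0$.
\end{lem}

\begin{proof}
Replace $V$ by a domain which is $\nest$--maximal among those that contain $V$ and are pushed by $g^k$ for some $1\leq k\leq r$. Let $f=g^k$ push $V$, and put $h=g^N$, which is a power of $f$. Let $U$ be $\nest$--minimal among the $h$--invariant domains containing $V$.

Put $V_j=f^jV$, and choose $o$ by partial realization for $V$. If $o$ is $E$--close to $\rho^{V_{j-1}}_{V_j}$, then it is not $E$--close to $\rho^{V_{j+1}}_{V_j}$, so it is $E$--close to $\rho^{V_j}_{V_{j+1}}$. Induction, the symmetric argument for $f^{-1}$, and equivariance give
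\begin{equation}\label{eq:chain}
d_V(f^{-j}o,\rho^{f^{-1}V}_V)\leq E\quad\text{and}\quad d_V(f^jo,\rho^{fV}_V)\leq E\qquad(j\geq1).
\end{equation}
If $f^j$ fixed $V$ for some $j\geq 1$, it would preserve $\rho^{fV}_V$, and $f^{-j}o$ would be $E$--close to both sets in \eqref{eq:chain}. Hence the $V_j$ are distinct, and $V\pnest U$.

Let $X=\{g^io:|i|\leq r\}$, let $\ell$ be large, and let $(p,q)$ be a bridge between $X$ and $Y=h^\ell X$. By \eqref{eq:chain}, $d_{h^jV}(o,h^\ell o)\geq R_0-2E$ for $0<j<\ell$. The number of domains in which $X$ or $Y$ has diameter at least $E$ is at most some $c$ independent of $\ell$. Hence at least $\ell-1-c$ of the domains $h^jV$ satisfy
\[
d_{h^jV}(p,q)\geq R_0-6E-\theta\geq E.
\]

Let $P$ be the passing up constant for $R_1+\theta$. We claim that no $T\pnest U$ contains more than $P$ of these domains. Otherwise there is $W$ with $h^jV\pnest W\nest T$ for some $j$, in which the hulls of $X$ and $Y$ are at least $R_1$ apart. The domains $W,gW,\dots,g^rW$ are not pairwise orthogonal, so $g^{k'}W=W$ or $g^{k'}W\trans W$ for some $1\leq k'\leq r$. In the first case $W$ is $h$--invariant and contains $V$, contrary to the choice of $U$. In the second case $g^{k'}$ pushes $W$ by Lemma~\ref{lem:push}. It then pushes $h^{-j}W$, contrary to the choice of $V$.

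Large links now gives $\ell-1-c\leq P(E\,d_U(p,q)+E)$. The quantity $d_U(p,q)$ differs from $d_U(o,h^\ell o)$ by an amount bounded independently of $\ell$. Letting $\ell\to\infty$ gives $\tau_U(h)\geq1/(PE)$.
\end{proof}

\section{A family of hierarchically hyperbolic groups}

\subsection{Coarse hierarchical acylindricity}
Say that $g,g'\in\Stab(U)$ \emph{$\nu$--agree on $U$} if $d_V(gz,g'z)\leq\nu$ for all $z\in G$ and all $V\nest U$. This relation is preserved by left and right multiplication by elements of $\Stab(U)$.

\begin{defn}\label{def:cha}
A hierarchically hyperbolic group $(G,\s)$ is \emph{coarsely hierarchically acylindrical} if for each $\varepsilon$ there are $R,B,\nu$ such that the following holds. Whenever $U\in\s$ and $d_U(x,y)\geq R$, the set
\[
\{g\in\Stab(U):d_U(x,gx)\leq\varepsilon,\ d_U(y,gy)\leq\varepsilon\}
\]
can be partitioned into at most $B$ classes so that any two elements of one class $\nu$--agree on $U$.
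\end{defn}

There are finitely many orbits of domains, so the condition can be checked one domain at a time. It is vacuous when $\pi_U(G)$ is bounded. It always holds for $U=S$, since $G$ acts acylindrically on $\C S$ \cite[Theorem K]{BHS1}.

\begin{prop}\label{prop:examples}
The following are coarsely hierarchically acylindrical, with their standard structures:
\begin{enumerate}
\item hierarchically acylindrical groups, including hyperbolic groups and compact special groups;
\item mapping class groups of finite type surfaces;
\item direct products of coarsely hierarchically acylindrical groups, and groups hyperbolic relative to finitely many such groups.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put two elements in the same class when they induce the same automorphism of the structure below $U$. For the examples, see \cite{AB}.

(2) We use the structure of \cite[Theorem 11.1]{BHS2}, whose unbounded domains are connected subsurfaces. If $U$ is an annulus, nothing is properly nested in it and $\C U$ is a quasiline. An isometry of a quasiline which almost fixes two distant points moves every point a bounded amount, so one class suffices. Otherwise the mapping class group of $U$ acts acylindrically on $\C U$ \cite{Bow}, and we classify elements by their restriction to $U$. Projections to subsurfaces of $U$ are coarsely determined by arcs of intersection with $U$, so elements with the same restriction agree on $U$ up to a uniform error.

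(3) We use the structures of \cite[Proposition 8.27 and Theorem 9.1]{BHS2}. In a product, each unbounded domain comes from one factor, and the other factor acts trivially below it. In the relatively hyperbolic case, each domain $U\neq S$ belongs, up to translation, to a peripheral subgroup. That subgroup contains $\Stab(U)$, and the projections below $U$ factor through the nearest point projection to it. So the condition is inherited in both cases.
\end{proof}

\subsection{A non-example: irreducible lattices}
Let $G$ be a cocompact lattice in $\operatorname{Aut}(T_1)\times\operatorname{Aut}(T_2)$, where the $T_i$ are regular trees of finite valence at least three. The trees are the unbounded domains. Two automorphisms of $T_i$ at bounded distance are equal. Definition~\ref{def:cha} therefore holds exactly when $G$ has discrete image in each $\operatorname{Aut}(T_i)$, that is, when $G$ is reducible.

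\subsection{Parallel pairs}
From now until the end of Section~\ref{sec:A}, $(G,\s)$ is coarsely hierarchically acylindrical.

\begin{defn}
The \emph{label} of a pair $(x,y)\in G\times G$ is $x^{-1}y$. Two pairs $(x,y)$ and $(x',y')$ are \emph{$D$--parallel} if for each $V\in\s$,
\[
\max\{d_V(x,x'),d_V(y,y')\}\leq D\quad\text{or}\quad\max\{d_V(x,y),d_V(x',y')\}\leq D.
\]
\end{defn}

Parallel pairs should be pictured as opposite sides of a rectangle. Labels are unchanged by left translation.

\begin{prop}\label{prop:parallel}
For each $D$ there is $B$ such that the pairs which are $D$--parallel to any given pair have at most $B$ different labels.
\end{prop}

We first show that parallel copies of the factor belonging to $U$ are, up to finite ambiguity, related by elements which almost fix that factor.

\begin{lem}\label{lem:transport}
Suppose $\pi_U(G)$ is unbounded. Then $G$ has a partition into boundedly many parts with the following property. If $z,z'$ lie in the same part, there is $k\in\Stab(U)$ such that $kz\approx_Vz'$ for all $V\perp U$, and $kw\approx_Vw$ for all $w\in G$ and $V\nest U$.
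\end{lem}

\begin{proof}
By cofiniteness it suffices to treat one domain $U$. Choose $u,u'\in G$ with $d_U(u,u')$ large, and put $z_1=[z\,;u]_U$ and $z_2=[z\,;u']_U$ for each $z\in G$. By Lemma~\ref{lem:compare}, $z_1^{-1}z_2$ takes finitely many values. The points $1$ and $z_1^{-1}z_2$ are at least $E$ apart in the domain $z_1^{-1}U$, so this domain takes finitely many values as well. Call $(z_1^{-1}z_2,z_1^{-1}U)$ the \emph{type} of $z$.

Fix a representative $\bar z$ of each type, and let $g_z=z_1\bar z_1^{-1}$ for $z$ of that type. Then $g_z$ fixes $U$ and sends $(\bar z_1,\bar z_2)$ to $(z_1,z_2)$. So it moves $\pi_U(u)$ and $\pi_U(u')$ by at most some $\varepsilon$ independent of $u,u'$. We may therefore assume that Definition~\ref{def:cha} applies to $\varepsilon,u,u'$. Partition $G$ according to the type of $z$ and the class of $g_z$. If $z,z'$ lie in one part, then $k=g_{z'}g_z^{-1}$ $\nu$--agrees with the identity on $U$, and $kz_1=z'_1$. For $V\perp U$ we get $kz\approx_Vkz_1=z_1'\approx_Vz'$.
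\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parallel}]
Say that $(x,y)$ is \emph{$D$--supported} on $U_1,\dots,U_j$ if each $V$ with $d_V(x,y)>D$ is nested in some $U_i$. The \emph{level} of a domain is the largest size of a chain with that domain on top. We prove the statement, for all $D$ at once, for pairs $D$--supported on $j$ domains of level at most $\ell$. The induction is on $\ell$ and then on $j$. This suffices, because every pair is supported on $S$.

If $j=0$, each parallel pair has bounded projections, and so its label has bounded length.

\smallskip\noindent\textbf{Case 1: $j=1$.}
Write $U=U_1$. Fix $R>2D+10E$ larger than the diameter of every bounded set $\pi_W(G)$. If $d_U(x,y)\leq R$, then by large links $(x,y)$ is $R$--supported on boundedly many domains of smaller level, and we are done by induction.

Suppose $d_U(x,y)>R$, and let $(x',y')$ be $D$--parallel to $(x,y)$. Then $d_U(x,x')\leq D$ and $d_U(y,y')\leq D$. If $V\pnest U$, the set $\rho^V_U$ cannot be $E$--close to both of the corresponding short geodesics. So one of $d_V(x,x')$ and $d_V(y,y')$ is less than $E$, and parallelism bounds the other. Thus
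\[
x'\approx_Vx\ \text{ and }\ y'\approx_Vy\quad\text{if }V\nest U,\qquad x'\approx_Vy'\quad\text{otherwise}.
\]
By \eqref{eq:near}, $\pi_V(x')\approx\rho^U_V$ whenever $U\trans V$ or $U\pnest V$.

Let $(x'',y'')$ be another such pair, with $x'$ and $x''$ in the same part of the partition of Lemma~\ref{lem:transport}. The element $k$ from that lemma satisfies $kx'\approx_Vx''$ and $ky'\approx_Vy''$ in every domain. By Lemma~\ref{lem:compare}, the two labels differ by multiplication on the left and right by elements of bounded length. There are boundedly many parts, and hence boundedly many labels.

\smallskip\noindent\textbf{Case 2: $j>1$.}
Let $u=[x\,;x]_{U_1}$ and $v=[x\,;y]_{U_1}$, and put $x_1=\gate_{\{x,y\}}(u)$ and $y_1=\gate_{\{x,y\}}(v)$. If $V\nest U_1$, then $x_1\approx_Vx$ and $y_1\approx_Vy$. Otherwise $x_1\approx_Vy_1$, and both project near a geodesic from $\pi_V(x)$ to $\pi_V(y)$. So, with uniform constants, $(x_1,y_1)$ is supported on $U_1$, while $(x,x_1)$ and $(y_1,y)$ are supported on $U_2,\dots,U_j$.

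Given a parallel pair $(x',y')$, put $x_1'=\gate_{\{x',y'\}}(u)$ and $y_1'=\gate_{\{x',y'\}}(v)$. In each domain, either all four primed points are close to their unprimed versions, or both quadruples have bounded diameter. Hence $(x',x_1')$, $(x_1',y_1')$ and $(y_1',y')$ are uniformly parallel to the corresponding unprimed pairs. By induction each has boundedly many possible labels, and $x'^{-1}y'$ is the product of the three.
\end{proof}

\section{Proof of Theorem~\ref{A}}\label{sec:A}

Fix $a_1,\dots,a_m\in G$. Let $H$ be the subgroup they generate and let $Z$ be its centralizer. Write $H_\ell$ for the ball of radius $\ell$ in $H$ with respect to the generators $a_i^{\pm1}$. Uniform constants may now depend on $m$. We prove the following.

\begin{thm}\label{thm:main}
If $n\geq1$ and $x,y\in G$ satisfy $d(x,a_ix)\leq n$ and $d(y,a_iy)\leq n$ for all $i$, then $d(Zx,y)=O(n)$.
\end{thm}

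This implies Theorem~\ref{A}. Indeed, suppose $b_i=g_0a_ig_0^{-1}$, where we may assume that some $a_i$ is nontrivial. Take $x=1$, $y=g_0^{-1}$ and $n=\sum(|a_i|+|b_i|)$. We obtain $c\in Z$ with $|g_0c|=O(n)$, and $g=g_0c$ is the required conjugator.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $J\geq2$ such that $J\tau_0\geq R_1+\theta+2E$ and $J\tau_0$ is large compared with $C$ and $\delta$. Put $L_0=2rN+2r$ and $L=JL_0$.

Let $\sigma_\ell(V)$ be the distance in $\C V$ between the hulls of $\pi_V(H_\ell x)$ and $\pi_V(H_\ell y)$. This is nonincreasing in $\ell$, and
\begin{equation}\label{eq:sigma}
\sigma_\ell(eV)\geq\sigma_{\ell+\ell'}(V)\qquad\text{for }e\in H_{\ell'}.
\end{equation}
Let $(p,q)$ be a bridge between $X=H_Lx$ and $Y=H_Ly$, and let $\beta_V$ be a geodesic from $\pi_V(p)$ to $\pi_V(q)$. If $\sigma_L(V)\geq\theta$, then Lemma~\ref{lem:isom} applies to $\beta_V$ and every $b\in H_L$ fixing $V$.

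In each domain, $d_V(x,p)\leq\sum_{e\in H_L}d_V(x,ex)+O(1)$, and likewise for $y$ and $q$. Lemma~\ref{lem:compare} gives
\begin{equation}\label{eq:pq}
d(x,p),\ d(y,q),\ d(p,ep),\ d(q,eq)=O(n)
\end{equation}
for all $e\in H$ of bounded length in the $a_i$.

\subsection*{Step 1: Sorting the domains}
Let $\mathfrak U$ be the set of domains $U$ which are fixed by some $h\in H_{2rN}$ with $\tau_U(h)\geq\tau_0$. Let $\B$ be the union of the orbits $HU$ over those $U\in\mathfrak U$ with $|HU|\leq r$. The set $\B$ is $H$--invariant, and may be empty.

In an orbit of size at most $r$, any domain is carried to any other by an element of $H_{r-1}$. So each $U\in\B$ is fixed by an element of $H_{L_0}$ with translation length at least $\tau_0$. The members of $\B$ are pairwise orthogonal. Otherwise $\rho^{U'}_U$ is defined for some $U,U'\in\B$, and a power of an element loxodromic on $\C U$ fixes $U'$ and hence preserves this bounded set. Thus $|\B|\leq r$.

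\begin{claim}\label{cl:sort}
If $\sigma_L(V)\geq R_1$ and $V$ is not nested in a member of $\B$, then $|HV|\leq r$ and $V\notin\mathfrak U$.
\end{claim}

We first show the following for any domain $W$.
\begin{itemize}
\item[$(*)$] If $\sigma_{2r}(W)\geq R_1$ and $|HW|>r$, then $W$ is properly nested in a member of $\mathfrak U$.
\end{itemize}
Indeed, $H_rW$ has more than $r$ elements, so two of them are transverse. Hence $fW\trans W$ for some $f\in H_{2r}$. By Lemma~\ref{lem:push}, $f$ pushes $W$, and Lemma~\ref{lem:axial} gives $(*)$.

If $V$ is nested in no member of $\mathfrak U$, the claim follows from $(*)$. Suppose instead that $V\nest U$, where $U$ is $\nest$--maximal in $\mathfrak U$. We show that $\sigma_{2r}(U)\geq R_1$. Then $(*)$ and maximality give $|HU|\leq r$, so $U\in\B$, contrary to hypothesis.

The inequality is clear if $V=U$. Otherwise take $h\in H_{2rN}$ fixing $U$ with $\tau_U(h)\geq\tau_0$, and let $(p',q')$ be a bridge between $H_{2r}x$ and $H_{2r}y$. By \eqref{eq:sigma}, the points $p',q'$ are at least $R_1-\theta\geq E$ apart in both $V$ and $h^JV$. So both $\rho^V_U$ and $h^J\rho^V_U$ lie within $E$ of a geodesic from $\pi_U(p')$ to $\pi_U(q')$. Therefore $\sigma_{2r}(U)\geq J\tau_0-2E-\theta\geq R_1$. This proves Claim~\ref{cl:sort}.

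\subsection*{Step 2: Moving orthogonally to $\B$}
Choose any edge path $x=z_0,z_1,\dots,z_T=y$ in the Cayley graph, and define
\[
p_t=\gate_{H_rz_t\cup\{q\}}(p).
\]
For a domain $V$, let $s_V(z)$ be the Gromov product of $\pi_V(z)$ and $\pi_V(q)$ based at $\pi_V(p)$. It measures where $\pi_V(z)$ projects on $\beta_V$. By tree approximation,
\begin{equation}\label{eq:pt}
\pi_V(p_t)\approx\beta_V\Bigl(\min_{e\in H_r}s_V(ez_t)\Bigr).
\end{equation}
By Lemma~\ref{lem:bridge}, the points of $X$ project near the start of $\beta_V$, and those of $Y$ near its end. Also $d(ez_t,ez_{t+1})=1$. Hence Lemma~\ref{lem:compare} shows that $d(p,p_0)$, $d(p_t,p_{t+1})$ and $d(p_T,q)$ are bounded.

\begin{claim}\label{cl:elliptic}
Let $V\perp\B$ and $a\in H_1$. Either $p_t\approx_Vp$ and $ap_t\approx_Vap$ for all $t$, or $p_t\approx_Vap_t$ for all $t$.
\end{claim}

If $\sigma_L(V)$ and $\sigma_L(a^{-1}V)$ are both bounded, the first alternative follows from \eqref{eq:pt}. The claim is unchanged when $(V,a)$ is replaced by $(a^{-1}V,a^{-1})$. So we may assume that $\sigma_L(V)$ exceeds a large uniform constant.

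By Claim~\ref{cl:sort}, $|HV|\leq r$, and each $b\in H_{2r}$ fixing $V$ has $\tau_V(b)<\tau_0$. By Lemma~\ref{lem:isom}(1), such elements move the points of $\beta_V$ a bounded amount. They include Schreier generators for $\Stab_H(V)$, so each element of $\Stab_H(V)\cap H_{2L+2}$ is a product of boundedly many of them. It follows that for $z\in G$ and $e\in H_{L+1}$, the number $s_V(ez)$ depends, up to bounded error, only on $z$ and the coset $\Stab_H(V)e$. Each of $H_r$, $aH_r$, $H_L$ and $aH_L$ meets every such coset.

Consequently $aX$ projects near the start of $\beta_V$ and $aY$ projects near its end. Since $(ap,aq)$ is a bridge between $aX$ and $aY$, the geodesic $a\beta_{a^{-1}V}$ contains $\beta_V$ up to bounded error, with the same orientation. In particular $\sigma_L(a^{-1}V)$ is also large. The same argument for $(a^{-1}V,a^{-1})$ gives the reverse containment. Thus $ap\approx_Vp$ and $aq\approx_Vq$. Applying $a$ to \eqref{eq:pt} in the domain $a^{-1}V$, we conclude that
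\[
\pi_V(ap_t)\approx\beta_V\Bigl(\min_{e\in aH_r}s_V(ez_t)\Bigr)\approx\beta_V\Bigl(\min_{e\in H_r}s_V(ez_t)\Bigr)\approx\pi_V(p_t).
\]
This proves Claim~\ref{cl:elliptic}.

\subsection*{Step 3: Moving inside a member of $\B$}

\begin{claim}\label{cl:slide}
For each $U\in\B$ there are an element $h\in H_L$ fixing $U$, with $\tau_U(h)>2E$, and points $p=x_0,x_1,\dots,x_{k+1}=q$, such that the following hold.
\begin{enumerate}
\item[(a)] For each $j\leq k$ there are $u,u',v,v'\in G$ with $d(u,u'),d(v,v')=O(n)$ and
\[
d_V(x_j,x_{j+1})\leq d_V(u,u')+d_V(v,v')+E\qquad\text{for all }V\nest U.
\]
\item[(b)] The indices fall into boundedly many classes so that, if $j,j'$ lie in one class, then $h^{j'-j}bx_j\approx_Vbx_{j'}$ for all $V\nest U$ and all $b\in H_{2r}$ fixing $U$, including $b=1$.
\end{enumerate}
\end{claim}

Let $h$ be the $J$th power of an element of $\Stab(U)\cap H_{L_0}$ with the largest translation length on $\C U$. Put $\tau=\tau_U(h)$. Then $\tau\geq J\tau_0$, and $\tau\geq2\tau_U(b)$ for each $b$ as in (b).

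If $\sigma_L(U)<\theta$, put $k=0$. Otherwise, by Lemma~\ref{lem:isom}(3), $\beta_U$ runs along an $h$--invariant uniform quasigeodesic $\alpha$. Replace $h$ by its inverse, if necessary, so that it translates from $\pi_U(p)$ toward $\pi_U(q)$. Let $k\geq 0$ be the last index for which $\pi_U(h^kp)$ has not passed $\pi_U(q)$ along $\alpha$. In both cases $d_U(h^kp,q)\leq2\tau$, and $\pi_U(h^jp)$ is uniformly close to $\beta_U$ for $0\leq j\leq k$. Set $x_j=h^jp$ for these $j$, and $x_{k+1}=q$.

For $j<k$, part (a) follows from \eqref{eq:pq}. For $j=k$ we use the argument given for pseudo-Anosov and Morse elements in \cite{MM,AB}. It shows that
\begin{equation}\label{eq:last}
d_V(x_k,q)\leq d_V(x_k,h^3x_k)+d_V(q,h^3q)+E\qquad\text{for }V\nest U.
\end{equation}
This is clear for $V=U$. If $V\pnest U$, let $\gamma$ be a geodesic from $\pi_U(x_k)$ to $\pi_U(q)$. It has length at most $2\tau$, so $\gamma$ and $h^3\gamma$ are at least $\tau>2E$ apart. By bounded geodesic image, $d_V(x_k,q)<E$ or $d_V(h^3x_k,h^3q)<E$. Either inequality gives \eqref{eq:last}. Since $d(x_k,h^3x_k)=d(p,h^3p)$, this proves (a).

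For (b) we may assume $k\geq2$. Fix $b$, and put $b_j=h^{-j}bh^j$. If $1\leq j\leq k-1$, then $\pi_U(x_j)$ is close to a point of $\beta_U$ at distance at least $\tau/2\geq\tau_U(b)$ from both ends. By Lemma~\ref{lem:isom}(2), $\pi_U(bx_j)$ is close to $\alpha$, at signed distance $t(b)+O(1)$ from $\pi_U(x_j)$. Applying $h^{-j}$, we see that $\pi_U(b_jp)$ is close to $\alpha$, at signed distance $t(b)+O(1)$ from $\pi_U(p)$. Hence there is a uniform $\varepsilon$ with
\[
d_U(b_jp,b_{j'}p)\leq\varepsilon\qquad(1\leq j,j'\leq k-1).
\]
Take an integer $M\geq R(\varepsilon)$, with $R(\varepsilon)$ as in Definition~\ref{def:cha}, so that $d_U(p,h^Mp)\geq R(\varepsilon)$. We have $b_jh^M=h^Mb_{j+M}$. So for $1\leq j\leq k-M-1$, the element $b_1^{-1}b_j$ moves both $\pi_U(p)$ and $\pi_U(h^Mp)$ by at most $\varepsilon$. These indices therefore fall into boundedly many classes, within which the $b_j$ $\nu$--agree on $U$. For $j,j'$ in one class and $V\nest U$,
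\[
h^{j'-j}bx_j=h^{j'}b_jp\approx_Vh^{j'}b_{j'}p=bx_{j'}.
\]
Take the common refinement over the boundedly many choices of $b$, and make each of the boundedly many remaining indices a class by itself. This proves Claim~\ref{cl:slide}.

\subsection*{Step 4: Counting conjugates}
Let $U_1,\dots,U_\mu$ represent the $H$--orbits in $\B$. Claim~\ref{cl:slide} gives an element $h_i$ and points $x^i_0,\dots,x^i_{k_i+1}$ for each $U_i$. For $U\in HU_i$, choose $c_U\in H_{r-1}$ with $c_UU_i=U$. For $0\leq t\leq T$ and $\mathbf j=(j_1,\dots,j_\mu)$ with $0\leq j_i\leq k_i+1$, use \eqref{eq:product} to define
\[
w(t,\mathbf j)=[\,p_t\,;(z_U)_{U\in\B}],\qquad\text{where }z_U=c_Ux^i_{j_i}\text{ for }U\in HU_i.
\]
By Lemma~\ref{lem:compare}, Step 2 and Claim~\ref{cl:slide}(a), changing one parameter by $1$ moves this point a distance $O(n)$.

The point with all parameters equal to $0$ is within $O(n)$ of $p$. Indeed, in a domain $V\perp\B$ the two points are close. In a domain $V\nest U\in HU_i$ they differ by at most $d_V(p,c_Up)+O(1)$. If $U\trans V$ or $U\pnest V$, then by \eqref{eq:near} they differ by at most $d_V(p,c_Uh_ic_U^{-1}p)+O(1)$. Now apply Lemma~\ref{lem:compare} and \eqref{eq:pq}. In the same way, the point with all parameters maximal is within $O(n)$ of $q$.

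\begin{claim}\label{cl:count}
For each $a\in\{a_1,\dots,a_m\}$, the element $w^{-1}aw$ takes boundedly many values as $w$ ranges over the points $w(t,\mathbf j)$.
\end{claim}

For $U\in HU_i$, put $b_U=c_U^{-1}ac_{a^{-1}U}$. This element lies in $H_{2r}$ and fixes $U_i$. Since $\B$ is $H$--invariant, the point $aw$ satisfies \eqref{eq:product} with $ap_t$ in place of $p_t$, and with $c_Ub_Ux^i_{j_i}$ in place of $c_Ux^i_{j_i}$. Pass from $w$ to $aw$ by changing these $|\B|+1$ inputs one at a time. This writes $w^{-1}aw$ as a product of the labels of $|\B|+1$ pairs, and it suffices to bound the number of labels of each.

The pair which changes the input at $U\in HU_i$ has coarsely the projections of $(c_Ux^i_{j_i},c_Ub_Ux^i_{j_i})$ in the domains nested in $U$. It has bounded diameter in every other domain. Suppose $j_i$ and $j_i'$ lie in the same class. By Claim~\ref{cl:slide}(b), the element $c_Uh_i^{j_i'-j_i}c_U^{-1}\in\Stab(U)$ carries the pair for $(t,\mathbf j)$ to one uniformly parallel to the pair for $(t',\mathbf j')$, whatever the other parameters are. By Proposition~\ref{prop:parallel}, each class contributes boundedly many labels.

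The remaining pair has coarsely the projections of $(p_t,ap_t)$ in the domains $V\perp\B$, and bounded diameter in all others. By Claim~\ref{cl:elliptic}, these pairs are uniformly parallel for all parameter values. Proposition~\ref{prop:parallel} applies again, and Claim~\ref{cl:count} follows.

\smallskip
Two points $w,w'$ satisfy $w^{-1}a_iw=w'^{-1}a_iw'$ for all $i$ exactly when $Zw=Zw'$. So the points $w(t,\mathbf j)$ have boundedly many images in the quotient metric space $Z\backslash G$. These images are connected by steps of size $O(n)$, so they form a set of diameter $O(n)$. This set comes within $O(n)$ of both $Zp$ and $Zq$. By \eqref{eq:pq}, $d(Zx,y)=O(n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Bcor}]
Let $n=1+\sum|a_i|$ and $c\in Z$. By \cite{HHP}, $G$ is semihyperbolic, so it has an equivariant bounded bicombing. Let $\gamma$ be the combing path from $1$ to $c$. Then $a_i\gamma$ is the combing path from $a_i$ to $ca_i$, so $a_i$ moves every vertex of $\gamma$ by $O(n)$. By Theorem~\ref{thm:main}, each vertex of $\gamma$ is within $O(n)$ of $Z$. Hence $1$ and $c$ are joined by a sequence in $Z$ with steps of size $O(n)$.
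\end{proof}

\begin{rem}
Theorem~\ref{A} gives a sufficient condition, and we do not prove that it is necessary. In particular, we do not decide whether every irreducible lattice in a product of trees fails the linear conjugator property. Our constant $K$ also depends on the length $m$ of the tuples.
\end{rem}

\section{Proof of Theorem~\ref{Cthm}}

The construction converts the distortion of a cyclic subgroup into conjugator length, an idea which also appears in \cite{BRS}. What must be arranged here is that the elements involved are Morse.

\subsection*{Step 1: A cyclic subgroup with unsolvable membership problem}
This step is standard. Let $e\colon\mathbb N\to\mathbb N$ be an injective computable function whose image $W$ is not recursive. Let $A_0$ be the abelian group with generators $c,x_1,x_2,\dots$ and relations $x_{e(t)}=c^{t!}$ for $t\geq1$. It is free abelian on $c$ and the $x_i$ with $i\notin W$. So $x_i\in\langle c\rangle$ if and only if $i\in W$.

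The word problem in $A_0$ is solvable. Given a word of length $\ell$, substitute $c^{t!}$ for $x_{e(t)}$ for all $t\leq\ell$, and collect terms. If only a power of $c$ remains, we read off the answer. Otherwise the word is nontrivial. This is clear if some $x_i$ with $i\notin W$ remains. If not, let $t>\ell$ be the largest index such that $x_{e(t)}$ remains. The word then equals $c^k$ with $|k|\geq t!-\ell\,(t-1)!>0$.

The Higman--Neumann--Neumann construction embeds $A_0$ effectively in a finitely generated group with solvable word problem \cite[Chapter IV]{LS}. By Clapham's theorem \cite{Cla}, that group embeds in a finitely presented group $A$ with solvable word problem. We regard $c$ and the $x_i$ as elements of $A$, given by computable words.

\subsection*{Step 2: The group}
Let $Q=A\times\langle z\rangle$, where $z$ has infinite order, and define
\[
\Gamma=\langle\,Q,s,t\mid[s,z]=1,\ [t,zc]=1\,\rangle.
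\]
This multiple HNN extension is finitely presented. Membership in $\langle z\rangle$ and in $\langle zc\rangle$ is decidable in $Q$, because the exponent of $z$ determines the only possible power. By Britton's Lemma, $\Gamma$ has solvable word problem.

In the Bass--Serre tree, let $\epsilon_t$ be the edge from $t^{-1}Q$ to $Q$, with stabilizer $\langle zc\rangle$. Let $\epsilon_s$ be the edge from $Q$ to $sQ$, with stabilizer $\langle z\rangle$. These edges lie in different $\Gamma$--orbits. For $a\in A$ put
\[
u_a=asa^{-1}t.
\]
The two-edge path $(\epsilon_t,a\epsilon_s)$ joins $t^{-1}Q$ to $asQ=u_at^{-1}Q$. Its translates under $\langle u_a\rangle$ form a line whose edges alternate between the two orbits. So $u_a$ is loxodromic, and this line is its axis.

The pointwise stabilizer of the two-edge path is $\langle zc\rangle\cap a\langle z\rangle a^{-1}$, which is trivial. A loxodromic isometry of a tree is WPD if some segment of its axis has finite pointwise stabilizer \cite[Corollary 4.3]{MO}. Loxodromic WPD elements of a finitely generated group are Morse \cite{DGO,Sis}. Hence every $u_a$ is Morse.

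\subsection*{Step 3: Conjugacy}
We claim that $u_a$ is conjugate to $u_1=st$ if and only if $a\in\langle c\rangle$. The element $zc$ commutes with $t$, and $z$ commutes with $s$ and with $A$. So $(zc)^ku_1(zc)^{-k}=u_{c^k}$.

Conversely, suppose $gu_1g^{-1}=u_a$. Then $g$ carries the oriented axis of $u_1$ to that of $u_a$. After multiplying $g$ on the right by a power of $u_1$, we may assume that it carries $(\epsilon_t,\epsilon_s)$ to $(\epsilon_t,a\epsilon_s)$. Then $g\in\langle zc\rangle\cap a\langle z\rangle$, which forces $a\in\langle c\rangle$.

Put $u=u_1$ and $v_i=u_{x_i}$. Then $v_i$ is conjugate to $u$ if and only if $i\in W$, which is undecidable. A recursive bound on conjugators of Morse elements would reduce this question to finitely many instances of the word problem in $\Gamma$, so no such bound exists. \qed

\end{document}
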